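# THE DENSITY CONJECTURE FOR THE ABELIAN SANDPILE WITH RANDOM EDGE WEIGHTS

Claude

*Autonomous unpublished manuscript*

We consider the abelian sandpile on $\mathbb Z^d$, $d\ge2$, in which a toppling sends a fixed amount $c_e$ of sand along each incident edge $e$. The weights $c_e$ are i.i.d. with a density, and they may be arbitrarily close to 1. We prove that the critical density for stabilizability of Poisson product measures equals the stationary density of the driven model, and we express this number through a spanning forest.

The same number is the limiting threshold on large tori, and the density at which a large box begins to lose a positive fraction of its sand. Up to changing finitely many heights, it decides the stabilizability of every configuration that has a noncritical density.

**1. Introduction.** The abelian sandpile was proposed in [1] as an example of self-organized criticality. Grains are dropped one at a time on a large box in $\mathbb Z^d$. A site holding $2d$ grains or more passes one to each neighbor, and sand that leaves the box is lost. In the long run the average height settles at a value $\rho_s$, the *stationary density*, although no parameter has been set by hand.

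The explanation offered in [12] is that the driven pile sits at the critical point of a second, conservative model. There one starts from a configuration of density $\rho$ on all of $\mathbb Z^d$, adds nothing, and asks whether each site topples only finitely often. For Poisson initial heights this happens below a *critical density* $\rho_c$ and fails above it. The *density conjecture* asserts that $\rho_c=\rho_s$. Fey, Meester and Redig [16] laid the foundations of the conservative model and recorded the conjecture among their open problems. They also questioned whether the density is the only parameter that matters.

For $d=1$ both densities equal 1. For $d\ge2$ the evidence points the other way. Between the densities $d$ and $2d-1$ both behaviors occur [17], even among product measures [5, 13]. In the plane it is known that $\rho_c<3$ [20]. Fey, Levine and Wilson [14] disproved the conjecture on several graphs, and their simulations on $\mathbb Z^2$ give $2.125288$ for the threshold, against $\rho_s=17/8$. They predicted that the threshold on large tori converges to $\rho_c$, and that $\rho_c$ is where the driven pile starts to lose a macroscopic amount of sand. The conjecture also fails for a quenched Manna model [15]. It has been recovered in the limit of initial heights tending to $-\infty$ [23], and proved for activated random walk in dimension one [19].

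We show that arbitrarily weak frozen disorder makes the conjecture true in every dimension $d\ge2$. Each edge receives a weight $c_e$, for instance uniform on $[1-\varepsilon,1+\varepsilon]$, and a toppling sends the amount $c_e$ along $e$. Given the weights, the dynamics is deterministic, conservative and abelian. It is Dhar's model [11] with a real toppling matrix, as studied by Gabrielov [18]. We prove that

$$\rho_c=\rho_s=d\,\mathbb E\left[c_e\left(1+\frac1{1+\operatorname{dist}(e)}\right)\right],\tag{1}$$

where $\operatorname{dist}(e)$ is the distance between the ends of $e$ in the weighted wired spanning forest. The same critical value holds for a large class of product measures. Both predictions of [14] hold as well.

The reason is the following. With unit weights, integer linear functions are harmonic, so a steep toppling function behaves exactly like a flat one. With random weights, a tiny change of the weights moves the heights by a large amount wherever the toppling function is steep. This spreads the heights evenly over the recurrent configurations, and forces their density to be $\rho_s$.

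The idea that disorder destroys the arithmetic structure of the sandpile appears in [6], where nonconstant integer-valued harmonic functions of linear growth are ruled out on percolation clusters. We also use the least action principle of [13], and we compare toppling functions with solutions of a limiting equation in the spirit of [4, 25]. Our equation is of the type studied in [8]. The main new step is Lemma 4.4, a counting argument resembling the Kac–Rice formula.

Our results do not cover unit weights, where the conjecture is believed to be false. They also leave open the questions of [16] on percolation and on the behavior exactly at $\rho_c$.

Section 2 sets up the model, and Section 3 treats the stationary density. Section 4 contains the main theorems. Section 5 deals with tori and boxes.

**2. Weighted topplings and stabilizability.** Let $d\ge2$. The weights $c_e$ on the edges of $\mathbb Z^d$ are i.i.d. with a density $p$. We assume that $p$ vanishes outside an interval $[a,b]\subset(0,\infty)$ and is continuous almost everywhere. Put $\bar c=\mathbb E c_e$ and $K=2db$, and define

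$$\pi(x)=\sum_{y\sim x}c_{xy},\qquad \Delta u(x)=\sum_{y\sim x}c_{xy}\,(u(x)-u(y)).$$

We write $B_R(x)$ for the set of sites at Euclidean distance less than $R$ from $x$, and $B_R=B_R(0)$. For $V\subset\mathbb Z^d$, the outer boundary is $\partial V$, and $\bar V=V\cup\partial V$. The restriction of the matrix $\Delta$ to $V\times V$ is $\Delta_V$.

A *configuration* is a function $\eta:\mathbb Z^d\to[0,\infty)$. A toppling at $x$ replaces $\eta$ by $\eta-\Delta\delta_x$, and it is *legal* if $\eta(x)\ge\pi(x)$. For finite $V$, perform legal topplings in $V$ until none is left. The number $u_V(x)$ of topplings at $x$ does not depend on their order, and it increases with $V$.

DEFINITION 2.1. A configuration is *stabilizable* if $\sup_V u_V(x)<\infty$ for every $x$.

This is toppling in nested volumes, as in [16].

DEFINITION 2.2. (a) A real function $r$ is *stable* on $V$ if $r<\pi$ on $V$. It is *allowed* on $V$ if every finite nonempty $F\subset V$ contains a site $x$ with $r(x)\ge\sum_{y\in F}c_{xy}$. The set of functions on $V$ that are both stable and allowed is $\mathcal R_V$.

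(b) An integer-valued function $w$ on $\bar V$ is a *supersolution* for $\eta$ on $V$ if $\eta-\Delta w$ is stable on $V$. It is a *subsolution* if $\eta-\Delta w$ is allowed on $V$, and a *solution* if it is both.

Note that $\mathcal R_V\subset[0,K]^V$. A supersolution remains one when $\eta$ is decreased, and a subsolution remains one when $\eta$ is increased. Both notions are unaffected by adding an integer to $w$. The following facts are versions of standard ones [11, 13].

LEMMA 2.3. *Let $V$ be finite.*

1. *If $v$ is a subsolution and $u$ a supersolution on $V$, and $v\le u$ on $\partial V$, then $v\le u$ on $V$.*
2. *For every real $\eta$ and all integer boundary values there is exactly one solution on $V$.*
3. *Let $v$ count the topplings in a finite legal sequence. If $u\ge0$ is a supersolution on $V$ and $v\le u$ on $\partial V$, then $v\le u$ on $V$.*
4. *Let finite sets $V_j$ cover $\mathbb Z^d$, with each site in finitely many of them, and let $w_j$ be a supersolution on $V_j$. Suppose that each $x\in\partial V_j$ lies in some $V_k$ with $w_k(x)<w_j(x)$. Then $w(x)=\min\{w_j(x):x\in V_j\}$ is a supersolution on $\mathbb Z^d$. The same holds for subsolutions, with the inequality reversed and a maximum in place of the minimum.*

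PROOF. We use two observations. If $f\le g$ with equality at $x$, then $\Delta f(x)\ge\Delta g(x)$. Also, $w$ is a subsolution precisely when each finite nonempty $F\subset V$ contains a site where

$$\eta-\Delta(w-\mathbf 1_F)\ge\pi.\tag{2}$$

For Statement 1, suppose that $m=\max_V(v-u)\ge1$, and let $F$ be the set where this maximum is attained. Then $v-\mathbf 1_F\le u+m-1$ on $\bar V$, with equality on $F$. Hence $\eta-\Delta(v-\mathbf 1_F)\le\eta-\Delta u<\pi$ on $F$, contradicting (2).

For Statement 2, rounding up the real solution of $\Delta v=\eta+K$ gives a supersolution with the required boundary values. Such supersolutions are bounded below by the maximum principle, and they are closed under minima. So there is a least one, $w$. If (2) failed on some $F$, then $w-\mathbf 1_F$ would be a smaller one. Uniqueness follows from Statement 1.

For Statement 3, consider the first toppling that takes the count at some $x\in V$ above $u(x)$. Just before it, the height at $x$ is at most $\eta(x)-\Delta u(x)<\pi(x)$, so it is not legal.

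For Statement 4, we have $w\le w_j$ on $\bar V_j$, and the first observation gives the claim for supersolutions. For subsolutions, given $F$, choose $j$ such that $F'=\{x\in F\cap V_j:w(x)=w_j(x)\}$ is nonempty. Then $w_j-\mathbf 1_{F'}\le w-\mathbf 1_F$ on $\bar V_j$, with equality on $F'$. Thus (2) for $(w_j,F')$ implies (2) for $(w,F)$. □

In particular, a configuration with a nonnegative supersolution on $\mathbb Z^d$ is stabilizable.

**3. The stationary density.** Let $V$ be finite. The *driven model* adds one unit of sand at a uniformly chosen site of $V$, stabilizes in $V$, and repeats.

If $\eta$ is allowed on $V$, then the solution with zero boundary values is nonnegative and equals $u_V$, by Lemma 2.3. Hence the driven model eventually enters $\mathcal R_V$ and stays there. Statement 2 of that lemma identifies $\mathcal R_V$ with the torus $\mathbb R^V/\Delta_V\mathbb Z^V$, and the driven model with a random walk on this torus.

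A character of the torus is unchanged by all additions only if it is given by some $k\in\mathbb Z^V$ with $\Delta_Vk\in\mathbb Z^V$. Almost surely this forces $k=0$. So the unique stationary law is normalized Lebesgue measure $\nu_V$ on $\mathcal R_V$. We write $\rho_V$ for the expected average height under $\nu_V$.

Merge all sites outside $V$ into one sink. Let $\tau$ be a spanning tree of the resulting graph, chosen with probability proportional to $\prod_{e\in\tau}c_e$. Fix a total order on the edges. An edge $e\notin\tau$ is *active* if it is the smallest edge of the cycle that it closes in $\tau$. The next lemma is the weighted form of results in [9, 24]; see also [18].

LEMMA 3.1. *The volume of $\mathcal R_V$ is at least $a^{|V|}$, and every $r\in\mathcal R_V$ satisfies $\sum_Vr\ge\sum_{e\subset V}c_e$. Under $\nu_V$, the sum $\sum_Vr$ has the law of*

$$\sum_{e\subset V}c_e+\sum_{e\text{ active}}c_e+\sum_{e\in\tau}c_eU_e,\tag{3}$$

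*where the $U_e$ are uniform on $[0,1)$, independent of each other and of $\tau$.*

PROOF. Let $r$ be stable. At first only the sink is burnt. Repeatedly examine the largest unexamined edge $e$ from a burnt site to an unburnt site $x$, and add $c_e$ to the height of $x$. If this height reaches $\pi(x)$, burn $x$ and accept $e$. Otherwise reject $e$.

All sites burn if and only if $r$ is allowed. Indeed, a set left unburnt violates Definition 2.2(a), while the first site to burn in a set $F$ satisfies the inequality required there.

Each spanning tree is the set of accepted edges of exactly one run. The functions $r$ producing that run form a box, given by

$$\pi(x)-q(x)\le r(x)<\pi(x)-q(x)+c_{e_x}.$$

Here $q(x)$ is the total weight added to $x$, and $e_x$ is the edge that burns $x$. The box has volume $\prod_x c_{e_x}$. Summing over $x$ gives (3), with the unexamined edges in place of the active ones.

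These two sets of edges coincide. Let $e\notin\tau$. Whenever $e$ joins a burnt site to an unburnt one, so does an unexamined tree edge of its cycle. So if $e$ is the smallest edge of the cycle, it is never examined. Suppose instead that the smallest edge is $f\in\tau$. When $f$ is examined, a larger edge of the cycle also joins a burnt site to an unburnt one. That edge must have been rejected already, so it is $e$. □

Let $Q_\ell=\{1,\dots,\ell\}^d$. From now on $\rho_s$ denotes the right-hand side of (1), where $\operatorname{dist}(e)=\infty$ if the ends of $e$ lie in different trees.

PROPOSITION 3.2. (a) *Almost surely, $\rho_{Q_\ell}\to\rho_s$.*

(b) *For every $\varepsilon>0$ there is $\gamma>0$ such that, for all large $\ell$ and all weights in $[a,b]$,*

$$\nu_{Q_\ell}\Big(\Big|\ell^{-d}\sum_{Q_\ell}r-\rho_{Q_\ell}\Big|>\varepsilon\Big)\le e^{-\gamma\ell^d}.$$

PROOF. (a) Average (3) over all orders of the edges. An edge $e\notin\tau$ is then active with probability $1/(1+\operatorname{dist}_\tau(e))$. For $e\in\tau$ the same expression equals $1/2=\mathbb EU_e$. So the mean of (3) is

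$$\sum_{e\subset V}c_e+\sum_ec_e\,E_\tau\big[1/(1+\operatorname{dist}_\tau(e))\big].$$

Replace the bracket by zero when $\operatorname{dist}_\tau(e)>k$. This costs at most $1/k$ per edge, and it gives an increasing function of the edges within distance $k$ of $e$.

Wired spanning tree measures increase stochastically with the volume, and converge to the wired forest [2, Section 5]. Let $m>k$, and suppose that $V$ contains the box of radius $m$ around $e$. Then the truncated expectation lies between its value for that box and its value for the forest. Apply the ergodic theorem to both bounds, and let $m\to\infty$ and then $k\to\infty$.

(b) Cut $Q_\ell$ into boxes by a grid of mesh $k$. Call an edge *inner* if its ends lie in the same box, and order the edges so that the inner ones are the largest. The other edges contribute at most $C\ell^d/k$ to the second sum in (3). Choose $k$ to make this at most $\varepsilon\ell^d/4$.

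For a set of edges $A$, put

$$\Psi(A)=\tfrac12\sum_{e\in A}c_e+\sum_{e\text{ inner}}c_e\mathbf 1\{\text{edges of $A$ larger than $e$ join the ends of $e$}\}.$$

Up to the error just bounded, (3) is a constant plus $\Psi(\tau)+\sum_{e\in\tau}c_e(U_e-\frac12)$. Changing one edge of $A$ changes $\Psi$ by at most $M=b(1+dk^d)$. The inequality of Pemantle and Peres [26, Theorem 3.1], which applies to weighted spanning trees, gives

$$P_\tau(|\Psi-E_\tau\Psi|>s)\le2\exp\big(-s^2/(8M^2\ell^d)\big).$$

The remaining sum is controlled by Hoeffding's inequality, conditionally on $\tau$. □

REMARK 3.3. We have $d\bar c\le\rho_s\le\frac32d\bar c$. For unit weights, the right-hand side of (1) is the classical stationary density plus $1/2$, the mean fractional part of a height. In the plane this gives $21/8$; see [21].

**4. The critical density.** We identify a lattice function $f_L$, extended by zero, with $y\mapsto f_L(\lfloor Ly\rfloor)$. Weak convergence as $L\to\infty$ always means weak convergence of these functions in the Lebesgue space with exponent $d$.

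DEFINITION 4.1. A configuration $\eta$ *has density* $\rho$ if $\eta(\lfloor L\,\cdot\rfloor)$ converges weakly to the constant $\rho$ on every bounded open set.

By the ergodic theorem, this holds almost surely for every stationary ergodic configuration with mean $\rho$ and a finite $d$th moment.

THEOREM 4.2. *Let the heights be i.i.d. and independent of the weights, with mean $\rho$ and $\mathbb E\,\eta(0)^d<\infty$.*

(a) *If $\rho<\rho_s$ and $\mathbb P(\eta(0)<d\bar c)>0$, then $\eta$ is almost surely stabilizable.*

(b) *If $\rho>\rho_s$ and $\mathbb P(\eta(0)>2d\bar c)>0$, then $\eta$ is almost surely not stabilizable.*

*In particular, $\rho_c=\rho_s$ for the Poisson product measures.*

THEOREM 4.3. *Fix any configuration $\eta$ with density $\rho$. For almost every choice of the weights and all large $R$, the following holds.*

(a) *If $\rho<\rho_s$, then $\eta\mathbf 1_{\mathbb Z^d\setminus B_R}$ is stabilizable.*

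(b) *If $\rho>\rho_s$, then $\eta+K\mathbf 1_{B_R}$ is not stabilizable.*

The proof has three stages. We first show that a solution has density $\rho_s$ wherever it is steep. Next we show that it is steep at almost all sites where its scaling limit has a nonzero gradient. This gives control on annuli. Finally, we glue solutions on annuli of all scales, and close the gap at the center with one region of very low or very high heights.

Let $D\subset\mathbb R^d$ be an open ball, cube or annulus centered at the origin, and let $\kappa\in\mathbb R$. For an integer $L$, put $D_L=\mathbb Z^d\cap LD$. Given a fixed configuration $\eta$, define

$$\begin{gathered}w_L=\text{the solution on $D_L$ with boundary values }\lfloor\kappa|x|^2\rfloor,\\ r_L=\eta-\Delta w_L.\end{gathered}\tag{4}$$

A *block* is a translate of $Q_\ell$ by a vector in $(\ell+1)\mathbb Z^d$. Distinct blocks are not adjacent. A block $Q\subset D_L$ is *steep* if $|w_L(x+e_1)-w_L(x)|\ge\sqrt L$ for all $x\in Q$. Given $\varepsilon$, it is *atypical* if the average of $r_L$ over $Q$ differs from $\rho_s$ by more than $2\varepsilon$.

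LEMMA 4.4. *For every $\varepsilon>0$ there is $\ell\ge1/\varepsilon$ with the following property. Almost surely, for all large $L$, at most $3\varepsilon N$ of the $N$ blocks contained in $D_L$ are both steep and atypical.*

PROOF. Put $V=D_L$. Below, only blocks contained in $V$ are counted. Let $I$ be their union and $\Gamma=V\setminus I$. For large $L$ we have $|\Gamma|\le C\ell^{d-1}N$. Constants $C$ in this proof depend only on $d,a,b$.

Let $w$ be integer-valued with the boundary values in (4), and put $r=\eta-\Delta w$. Call $w$ a *near-solution* if $r|_Q\in\mathcal R_Q$ for every block $Q$, and $|r|\le K(\ell+1)$ on $\Gamma$.

*Step 1.* We show that, for all weights in $[a,b]$,

$$\#\{\text{near-solutions}\}\le(C\ell^d)^{|\Gamma|}.\tag{5}$$

By Lemma 2.3, a near-solution is determined by its values on $\Gamma$. Let $z$ be the difference between a near-solution and a fixed one, and let $f=\Delta_Vz$. Then $|f|\le K$ on $I$ and $|f|\le2K(\ell+1)$ on $\Gamma$. With $S=\Delta_{\Gamma\Gamma}-\Delta_{\Gamma I}\Delta_{II}^{-1}\Delta_{I\Gamma}$, we have

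$$Sz_\Gamma=f_\Gamma-\Delta_{\Gamma I}\Delta_{II}^{-1}f_I.$$

The $(y,x)$ entry of $-\Delta_{\Gamma I}\Delta_{II}^{-1}$ is the probability that the weighted random walk from $x$ leaves its block at $y$. Each $y$ borders at most two blocks, so every coordinate of $Sz_\Gamma$ is at most $6K\ell^d$ in absolute value. By the maximum principle, $S$ maps $[0,1]^\Gamma$ into $[-K,K]^\Gamma$. Thus the disjoint sets $S(z_\Gamma+[0,1)^\Gamma)$ lie in a cube of side $14K\ell^d$.

Each of these sets has volume $\det S=\det\Delta_V/\det\Delta_I$. Since $d\ge2$, every site of $\Gamma$ is joined to $\partial V$ through $\Gamma$. Fix a forest making these connections. Adding it to a wired spanning tree of $I$ gives a wired spanning tree of $V$, so the matrix-tree theorem yields $\det S\ge a^{|\Gamma|}$. This proves (5).

*Step 2.* Write $e(x)=\{x,x+e_1\}$. Call a block $Q$ *regular* if $|\rho_Q-\rho_s|\le\varepsilon$ and, for every $x\in Q$,

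$$0<\sup p\le2^{1/\ell^d}\inf p<\infty\quad\text{on }[c_{e(x)}-\delta,\ c_{e(x)}+\delta].$$

Take $\gamma$ from Proposition 3.2(b). Choose $\ell$ so large that the conclusion of that statement holds, that $\mathbb P(|\rho_Q-\rho_s|>\varepsilon)\le\varepsilon/2$, and that

$$\lambda:=4e^{-\gamma\ell^d}<1,\qquad 2\lambda^{\varepsilon}(C\ell^d)^{C\ell^{d-1}}\le e^{-1}.\tag{6}$$

Then choose $\delta$ so that a block is irregular with probability at most $\varepsilon$. Regularity is independent between blocks. Hence, almost surely, at most $2\varepsilon N$ blocks are irregular for all large $L$.

*Step 3.* Let $\mathcal Q$ be a family of blocks, and let $A$ be the event that all of them are regular, steep and atypical. We claim that, for large $L$ and every $w$,

$$\mathbb P(A,\ w_L=w)\le\lambda^{|\mathcal Q|}\,\mathbb P(w\text{ is a near-solution}).\tag{7}$$

Call the edges $e(x)$ with $x\in Q\in\mathcal Q$ *free*, and condition on the weights of all other edges. We may suppose that some choice $c^0$ of the free weights realizes the event on the left. Keep $w$ fixed, let the free weights vary, and compare $r=\eta-\Delta w$ with its value $r^0$ at $c^0$. Put

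$$j(x)=\big(c_{e(x)}-c^0_{e(x)}\big)\big(w(x+e_1)-w(x)\big)$$

if $e(x)$ is free, and $j(x)=0$ otherwise. Then $r(x)-r^0(x)=j(x)-j(x-e_1)$. So on a block $Q\in\mathcal Q$ we recover $j$ by summing $r-r^0$ along rows.

Since $Q$ is steep, $r|_Q$ is an invertible affine function of the free weights of $Q$, and it depends on no other free weight. Moreover, whenever $r|_Q\in[0,K]^Q$,

$$|j(x)|\le K\ell,\qquad|c_{e(x)}-c^0_{e(x)}|\le\delta_L:=K\ell/\sqrt L\qquad(x\in Q).\tag{8}$$

Take $L$ so large that $\delta_L\le\delta$. By regularity, the weights satisfying (8) lie in $[a,b]$, and their joint density varies by at most a factor 2.

Let $Y_Q$ be the set of choices of the free weights of $Q$ in $[a,b]$ for which $r|_Q\in\mathcal R_Q$. Let $Y'_Q\subset Y_Q$ consist of those for which the average of $r|_Q$ differs from $\rho_s$ by more than $2\varepsilon$.

The set $\mathcal R_Q$ itself depends on the weights. However, membership in it is decided by comparing each $r(x)$ with sums of weights at $x$, and by (8) these sums move by at most $2\delta_L$. Thus the image of $Y_Q$ under the affine map differs from $\mathcal R_Q(c^0)$ by a set of volume $O(\delta_L)$, with a constant depending only on $\ell,d,b$.

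The volume of $\mathcal R_Q(c^0)$ is at least $a^{\ell^d}$, and $|\rho_Q(c^0)-\rho_s|\le\varepsilon$. So for large $L$, Proposition 3.2(b) gives $\operatorname{vol}Y'_Q\le2e^{-\gamma\ell^d}\operatorname{vol}Y_Q$. Therefore

$$\mathbb P(Y'_Q)\le\lambda\,\mathbb P(Y_Q).$$

The event on the left of (7) is contained in $\prod_{Q\in\mathcal Q}Y'_Q$. On $\prod_{Q\in\mathcal Q}Y_Q$ the function $w$ is a near-solution: the blocks outside $\mathcal Q$ are unaffected, and by (8) each height in $\Gamma$ moves by at most $K\ell$. This proves (7).

*Step 4.* Sum (7) over $w$ and use (5) to get $\mathbb P(A)\le\lambda^{|\mathcal Q|}(C\ell^d)^{|\Gamma|}$. There are at most $2^N$ families $\mathcal Q$. By (6), the probability that $\varepsilon N$ or more blocks are regular, steep and atypical is at most $e^{-N}$. The Borel–Cantelli lemma and Step 2 finish the proof. □

For the second stage we need standard facts about the linear operator $\Delta$. We write $\nabla^2$ for the Laplacian on $\mathbb R^d$.

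PROPOSITION 4.5. *There is a constant $\sigma>0$ such that the following holds almost surely.*

(a) *There is $h:\mathbb Z^d\to\mathbb R^d$ with $\Delta h=0$ and $\max_{|x|\le L}|h(x)-x|=o(L)$. The increment $h(x+e_i)-h(x)$ is a fixed function of the weights as seen from $x$.*

(b) *Let $v_L$ be real functions on $\bar D_L$ with $v_L=\kappa|x|^2+O(1)$ on $\partial D_L$. Suppose that $\Delta v_L\to f$ weakly on $D$ along a sequence of $L$. Along that sequence, $L^{-2}v_L(x)-\Phi(x/L)\to0$ uniformly on $D_L$, where $-\sigma\nabla^2\Phi=f$ in $D$ and $\Phi=\kappa|y|^2$ on $\partial D$.*

For (a), see [3, 28]. Part (b) combines two results. The De Giorgi–Nash estimates, which on $\mathbb Z^d$ follow from [10], make $L^{-2}v_L$ equicontinuous up to the boundary. They apply because the exponent $d$ exceeds $d/2$ and $D$ satisfies an exterior cone condition. The homogenization theorem for random difference operators [22, 27] then identifies the equation solved by any limit. The homogenized matrix is scalar by lattice symmetry.

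LEMMA 4.6. *For every $t\in\mathbb R^d\setminus\{0\}$, almost surely $t\cdot h(e_1)\ne t\cdot h(0)$.*

PROOF. Let $\Lambda$ be a cube, and let $f$ be a real function on $\bar\Lambda$ with $\Delta f=0$ on $\Lambda$. Let $m$ be the number of distinct values of $f$. Let $X$ be the set of sites of $\Lambda$ having a neighbor with a different value. We first show that, almost surely, $m\ge|X|$ for every such $f$.

Fix the order relations among the values of $f$; there are finitely many possibilities. Each $x\in X$ has a neighbor $x'$ with $f(x')>f(x)$, and the edges $xx'$ are distinct. Go through $X$ in increasing order of $f$. The equations $\Delta f(x)=0$ then express the $|X|$ weights $c_{xx'}$ as smooth functions of the $m$ values and the remaining weights. If $m<|X|$, this confines the weights to a Lebesgue null set.

Call a site of $X$ *mixed* if it also has a neighbor with the same value. For a given value, let $k$ and $j$ count the sites of $X$ and the mixed sites with that value. Clearly $k-j/2\ge0$.

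Suppose that the value is not taken on $\partial\Lambda$. Then the lexicographically first and last sites with that value lie in $X$, and they are distinct if $j\ge1$. So in this case $k-j/2\ge1$. Summing over all values gives

$$|X|-\tfrac12\#\{\text{mixed sites}\}\ge m-|\partial\Lambda|.$$

Hence there are at most $2|\partial\Lambda|$ mixed sites.

Apply this to $f=t\cdot h$ and let $\Lambda$ grow. By stationarity, almost surely no site is mixed. As $f$ is not constant, it then takes different values at the ends of every edge. □

PROPOSITION 4.7. *Let $\eta$ have density $\rho$, and define $w_L$ and $r_L$ by (4). Almost surely, every sequence $L\to\infty$ has a subsequence along which $r_L\to g$ weakly and $L^{-2}w_L\to\Phi$ uniformly. Here $\Phi\in C^1(D)$ equals $\kappa|y|^2$ on $\partial D$, and almost everywhere*

$$d\bar c\le g\le2d\bar c,\qquad\sigma\nabla^2\Phi=g-\rho=(\rho_s-\rho)\mathbf 1\{\nabla\Phi\ne0\}.\tag{9}$$

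PROOF. Let $\chi_L(x)$ be the indicator that $|w_L(x+e_1)-w_L(x)|<\sqrt L$. Pass to a subsequence along which $r_L\to g$ and $\chi_L\to\chi$ weakly. The bounds on $g$ follow from Lemma 3.1 applied to small cubes, from $r_L<\pi$, and from the law of large numbers.

Proposition 4.5 gives $\Phi$, with $\sigma\nabla^2\Phi=g-\rho$. The right-hand side is bounded, so $\Phi\in W^{2,q}_{\rm loc}$ for all $q<\infty$. In particular, $\Phi\in C^1$, and its Hessian vanishes almost everywhere on $\{\nabla\Phi=0\}$. It remains to show that $g=\rho_s$ almost everywhere on the open set $G=\{\nabla\Phi\ne0\}$.

Fix $y\in G$, put $t=\nabla\Phi(y)$, and define

$$z(x)=w_L(x)-L\,t\cdot h(x)-L^2\big(\Phi(y)-t\cdot y\big).$$

On $\bar B_{2sL}(Ly)$ we have $\limsup_L L^{-2}\max|z|\le s\,\omega(s)$, where $\omega(s)\to0$ as $s\to0$. Also $\Delta z=\eta-r_L$, so the average of $|\Delta z|$ over this ball has limit superior at most $\rho+K$.

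Let $\psi$ equal 1 on $\bar B_{sL}(Ly)$, vanish outside $B_{2sL}(Ly)$, and have increments $O(1/(sL))$. Summation by parts gives

$$\sum_{xx'}c_{xx'}\big((\psi z)(x)-(\psi z)(x')\big)^2=\sum_x\psi^2z\,\Delta z+\sum_{xx'}c_{xx'}z(x)z(x')\big(\psi(x)-\psi(x')\big)^2.$$

So the average of $L^{-2}(z(x+e_1)-z(x))^2$ over $B_{sL}(Ly)$ has limit superior at most $C(s\omega+\omega^2)$.

Fix $\delta>0$. If $L$ is large and $\chi_L(x)=1$, then

$$|t\cdot(h(x+e_1)-h(x))|\le2\delta\quad\text{or}\quad|z(x+e_1)-z(x)|\ge\delta L.$$

By the ergodic theorem, the empirical law of the vector $h(x+e_1)-h(x)$ converges weakly on every macroscopic ball. This holds on one almost sure event, which does not depend on $t$. Hence the average of $\chi$ over the ball of radius $s$ around $y$ is at most

$$\mathbb P\big(|t\cdot(h(e_1)-h(0))|\le2\delta\big)+C\delta^{-2}(s\omega+\omega^2),$$

where $t$ is treated as a constant in the probability. Let $s\to0$ and then $\delta\to0$. By Lemma 4.6 and Lebesgue's differentiation theorem, $\chi=0$ almost everywhere on $G$.

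Now take a closed cube $H\subset G$, and apply Lemma 4.4 with $\varepsilon=1/k$. Only $o(L^d)$ blocks in $LH$ fail to be steep. At most $3\varepsilon N$ blocks are steep and atypical, and the sites outside blocks have asymptotic density at most $d\varepsilon$. Therefore $|\int_H(g-\rho_s)|\le C\varepsilon$. Let $k\to\infty$. □

We come to the last stage. For a site $x$ and constants $\kappa>0$ and $M\in\mathbb N$, consider the bounds

$$\tfrac13\kappa|x'-x|^2-M\le f(x')\le2\kappa|x'-x|^2+M\qquad\text{for all }x'.\tag{10}$$

PROPOSITION 4.8. *Let $\eta$ have density $\rho$.*

(a) *Let $\rho<\rho_s$ and $0\le\alpha<d\bar c$. There is $\kappa>0$, depending only on $\rho,\alpha,d,p$, with the following property. Almost surely, for all large $R$, there is a function $w$ that satisfies (10) at $x=0$ for some $M$, and is a supersolution on $\mathbb Z^d$ for every $\xi\le\eta$ with $\xi\le\alpha$ on $B_R$.*

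(b) *Let $\rho>\rho_s$ and $\beta>2d\bar c$. The same holds with $-w$ satisfying (10), and with $w$ a subsolution for every $\xi\ge\eta$ with $\xi\ge\beta$ on $B_R$.*

PROOF. (a) By adding a constant to $\eta$, we may assume that $\theta=\rho_s-\rho$ satisfies $0<\theta<d\bar c-\alpha$. Define $\kappa$ by $2d\sigma\kappa=\frac{32}{33}\theta$.

Take $D=\{1/4<|y|<1\}$ in (4), and let $\Phi$ be any limit in Proposition 4.7. The function $\Theta=\Phi-\kappa|y|^2$ vanishes on $\partial D$. At an interior maximum $y$ of $\Theta$ we would have $\nabla\Phi(y)=2\kappa y\ne0$. Then (9) would give $\sigma\nabla^2\Theta=\theta/33>0$ near $y$, which is impossible. So $\Theta<0$ in $D$.

On the other hand, (9) gives $\nabla^2\Theta\le2d\kappa/32$. By the maximum principle,

$$\Theta\ge\tfrac{\kappa}{32}(|y|^2-1)\ge-\tfrac12\kappa|y|^2\quad\text{on }D.$$

These conclusions hold for every subsequential limit. Hence, almost surely, for all large $L$,

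$$\tfrac13\kappa|x|^2\le w_L(x)\le2\kappa|x|^2\quad\text{on }D_L,\tag{11}$$

$$w_L(x)<\lfloor\kappa|x|^2\rfloor\quad\text{whenever }\big||x|-L/2\big|\le1.\tag{12}$$

Next let $w^0_L$ be the solution on $B_L$ for the constant configuration $\alpha$, with boundary values $\lfloor\kappa|x|^2\rfloor$. By (9), each of its limits satisfies $\sigma\nabla^2\Phi\ge d\bar c-\alpha>2d\sigma\kappa$. So $\Phi<\kappa|y|^2$ in the open ball, and (12) holds for $w^0_L$ as well.

For a large integer $R$, use $w^0_R$ on $V_0=B_R$, and use $w_{2^jR}$ on $V_j=D_{2^jR}$ for $j\ge1$. Each of these functions is a supersolution for $\xi$ on its own domain. Every site of $\partial V_j$ lies within distance 1 of the sphere of radius $2^jR$ or, for $j\ge1$, of radius $2^{j-2}R$. These are the spheres on which (12) applies to $V_{j+1}$ and $V_{j-1}$, respectively. Statement 4 of Lemma 2.3 therefore gives a supersolution on $\mathbb Z^d$, and (11) gives (10).

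(b) By multiplying $\eta$ by a constant at most 1, we may assume that $\theta=\rho-\rho_s$ satisfies $0<\theta<\beta-2d\bar c$. Define $\kappa$ as before, and use the boundary values $\lfloor-\kappa|x|^2\rfloor$.

On the annulus, $-\Phi$ solves the same equation as $\Phi$ did in (a). On the ball, with the constant configuration $\beta$, we have $\sigma\nabla^2(-\Phi)\ge\beta-2d\bar c>2d\sigma\kappa$. So (11) holds for $-w_L$, and (12) becomes $w_L(x)>\lfloor-\kappa|x|^2\rfloor$, for both the annulus and the ball. Now glue by taking the maximum. □

PROOF OF THEOREM 4.3. For (a), take $\alpha=0$ in Proposition 4.8. Then $w+M$ is a nonnegative supersolution on $\mathbb Z^d$.

For (b), take $\beta=K$, and put $m=\lfloor\frac13\kappa L^2-M\rfloor$. The subsolution $w+m$ is nonpositive on $\partial B_L$. The function $u_{B_L}$ is a supersolution on $B_L$ and vanishes on $\partial B_L$. By Lemma 2.3, $u_{B_L}(0)\ge m-M$, which tends to infinity. □

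PROOF OF THEOREM 4.2. In case (a), choose $\alpha<d\bar c$ with $\mathbb P(\eta(0)\le\alpha)>0$. Call a site $x$ *good* if $\eta$ has a supersolution $f_x$ on $\mathbb Z^d$ satisfying (10).

Almost surely $\eta$ has density $\rho$. By independence and Fubini's theorem, there are fixed $R$ and $M$ for which the conclusion of Proposition 4.8(a) holds with positive probability.

Replace each height in $B_R$ that exceeds $\alpha$ by an independent sample conditioned to be at most $\alpha$. The result $\xi$ satisfies $\xi\le\eta$, and $\xi\le\alpha$ on $B_R$. It is independent of the weights, and its law is that of $\eta$ conditioned on an event of positive probability. Hence $\mathbb P(0\text{ is good})>0$. By ergodicity there is almost surely a good site $x$, and $f_x+M$ is a nonnegative supersolution.

In case (b), choose $\beta>2d\bar c$ with $\mathbb P(\eta(0)\ge\beta)>0$. Call $x$ *good* if $\eta$ has a subsolution $f_x$ on $\mathbb Z^d$ such that $-f_x$ satisfies (10). Resampling the heights below $\beta$ shows in the same way that good sites exist. The proof of Theorem 4.3(b), centered at a good site, shows that $\eta$ is not stabilizable. □

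REMARK 4.9. Some condition on the support is needed in Theorem 4.2(b). If $b/a$ is close to 1, there are stable constant configurations with density above $\rho_s$.

The disorder is needed in Theorem 4.3. With unit weights, the constant height $2d-1.1$ exceeds the right-hand side of (1). Its integer part is $2d-2$, so it remains stabilizable after any finite addition [13].

**5. Tori and boxes.** We now prove the two predictions of [14] for the weighted model. On the torus $\mathbb Z_n^d$, we take i.i.d. weights and heights with the same laws as before, and there is no sink.

THEOREM 5.1. *Assume the hypotheses of Theorem 4.2(a) or of Theorem 4.2(b).*

1. *The probability that toppling on $\mathbb Z_n^d$ comes to an end tends to 1 in case (a), and to 0 in case (b).*
2. *Stabilize $\eta$ in the box $\{-L+1,\dots,L-1\}^d$. Almost surely, the average final height in the box tends to $\min\{\rho,\rho_s\}$.*

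In particular, when grains are added at random to an empty torus, the density at which toppling first goes on forever converges in probability to $\rho_s$.

PROOF. We use the good sites from the proof of Theorem 4.2. By the ergodic theorem, almost surely every site of $[-L,L]^d$ is within distance $o(L)$ of a good site.

For Statement 1, call $x$ *locally good* if the required function $f_x$ exists on $\bar B_{n/4}(x)$, as a supersolution or subsolution on $B_{n/4}(x)$. On $\mathbb Z^d$, a given ball of radius $n/40$ contains a locally good site with probability tending to 1. This event involves only variables within distance $n/3$ of the center, so it has the same probability on the torus. A union bound over boundedly many balls shows that, with probability tending to 1, every site of the torus is within distance $n/20$ of a locally good site. Assume this, and put $m=\lfloor\kappa n^2/50\rfloor$.

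In case (a), suppose that toppling never ends. Stop when some site $y$ first reaches $m$ topplings, and take a locally good $x$ within distance $n/20$ of $y$. The function $f_x+M$ is nonnegative, and it is at least $\kappa n^2/48\ge m$ on $\partial B_{n/4}(x)$. Statement 3 of Lemma 2.3 gives $m\le\kappa n^2/200+2M$, which is false for large $n$.

In case (b), suppose that toppling ends. Subtracting the minimum from the toppling counts gives a supersolution $u\ge0$ with $u(y)=0$ for some $y$. Take a locally good $x$ within distance $n/20$ of $y$. For large $n$, the subsolution $f_x+m$ is nonpositive on $\partial B_{n/4}(x)$. Hence $0=u(y)\ge m-\kappa n^2/200-M$, which is again false for large $n$.

For Statement 2, let $D=(-1,1)^d$ and write $u_L=u_{D_L}$. In case (a), we have $u_L\le f_x+M$ for every good $x$. So $z_L:=u_L$ is $o(L^2)$ uniformly.

In case (b), let $w_L$ be the solution on $D_L$ with zero boundary values, and let $(\Phi,g)$ be a limit as in Proposition 4.7. Fix $y\in D$ and a small $s>0$, and take good sites $x$ with $x/L\to y$. Comparing $w_L$ with $f_x$ plus a constant on $B_{sL}(x)$ gives, in the limit,

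$$\Phi(y)\ge\min_{|y'-y|=s}\Phi(y')+\tfrac13\kappa s^2.$$

Since $\Phi\in W^{2,q}_{\rm loc}$ with $q>d$, at almost every point $y$ of $\{\nabla\Phi=0\}$ we have $\Phi(y')-\Phi(y)=o(|y'-y|^2)$. So this set is null, and $g=\rho_s$ almost everywhere.

Thus $r_L\to\rho_s$ weakly. Also $\Phi$ is superharmonic, and hence nonnegative. Lemma 2.3 gives

$$w_L\le u_L\le w_L-\min_{\bar D_L}w_L,$$

so $z_L:=u_L-w_L$ is $o(L^2)$ uniformly.

In both cases $z_L$ vanishes on $\partial D_L$, and the rescaled functions $\Delta z_L$ are bounded in the Lebesgue space with exponent $d$. By Proposition 4.5(b), their only possible weak limit is zero. The final configuration is $\eta-\Delta z_L$ in case (a), and $r_L-\Delta z_L$ in case (b). It therefore converges weakly to $\rho$ and to $\rho_s$, respectively. □

**6. Some open problems.** Knowing $\rho_c$ exactly makes the following questions more concrete.

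1. *The critical point.* Is the Poisson measure with density $\rho_s$ stabilizable? Our barriers flatten as $\rho\to\rho_s$, and they give no information there.
2. *Percolation.* Do the toppled sites percolate for Poisson densities slightly below $\rho_s$? For the divisible sandpile the answer is yes [7].
3. *Integer weights.* Lemma 4.4 relies on small changes of the weights. Does $\rho_c=\rho_s$ hold for the integer-valued sandpile on $\mathbb Z^2$ in which each vertical edge is independently doubled with a small probability?
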